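# Two-sided density bounds and Poisson statistics for the Coulomb gas in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare the correlation functions of the Coulomb gas with those of a Poisson process whose intensity is the thermal equilibrium density $\mu$. The comparison is pointwise, two-sided and uniform in the particle number. In dimension $d\ge3$ it gives $e^{-C\beta}\mu\le\rho_1\le e^{C\beta}\mu$ on all of $\mathbb R^d$, at high and low temperature. This sharpens Thoma's confinement estimate and adds the matching lower bound. In every dimension $d\ge2$ we prove Thoma's conjecture that the microscopic process is asymptotically Poisson whenever $\beta_N\to0$, with a total variation rate that is optimal for $d\ge3$. We also locate the outermost particle.

## 1. Introduction

### 1.1 Setting

We use the normalization of Thoma [T]. Let $g(x)=-\log|x|$ if $d=2$ and $g(x)=|x|^{2-d}$ if $d\ge3$, so that $-\Delta g=c_d\delta_0$. Write $h^\nu=g*\nu$ and $\nu(f)=\int f\,d\nu$. We identify densities with measures, and a configuration with $X=\sum_i\delta_{x_i}$. The Coulomb gas is
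$$\mathbb P(dX)\propto e^{-\beta H(X)-\beta\sum_{i=1}^NV(x_i)}dX,\qquad H(X)=\sum_{i<j}g(x_i-x_j),\qquad V=N^{2/d}V_1(N^{-1/d}\,\cdot).$$
Its correlation functions are $\rho_k$. Put $\theta=\beta N^{2/d}$.

Let $\mu_\infty$ be the equilibrium measure of mass $N$, with support $\Sigma=N^{1/d}\Sigma_1$. The effective potential
$$\zeta=h^{\mu_\infty}+V-\text{const}=N^{2/d}\zeta_1(N^{-1/d}\,\cdot)$$
is nonnegative and vanishes on $\Sigma$. The thermal equilibrium density $\mu=\mu_{\theta,1}(N^{-1/d}\,\cdot)$ has mass $N$ and solves
$$\mu\, e^{\beta h^\mu}=\text{const}\cdot e^{-\beta V}.\tag{1.1}$$

We make assumptions (A1)–(A6) of [T]:

- $\theta\ge\theta_*>2$, $V_1\in C^2$, and $V_1+g\to\infty$ at infinity.
- If $d\ge3$, then $e^{-\theta_*V_1/2}$ is integrable. If $d=2$, then $e^{-\theta_*(V_1+g)/2}$ and $e^{-\theta_*(V_1+g)}|x|\log^2|x|$ are integrable on $\{|x|\ge1\}$.
- $\partial\Sigma_1$ is $C^{1,1}$, $\Delta V_1\ge\alpha>0$ near $\Sigma_1$, and $\zeta\ge\alpha\min(\operatorname{dist}(\cdot,\Sigma)^2,N^{2/d})$.

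Then $\mu_\infty=c_d^{-1}\Delta V\,\mathbf 1_\Sigma$. Since $\zeta_1=V_1+g+O(1)$ at infinity, $e^{-\theta_*\zeta_1}$ is integrable, and it has a first moment if $d=2$.

Beyond classical potential theory we use one result, due to Armstrong and Serfaty [AS2, Theorem 1] (see [T, Proposition 4.3] for this form). Under these assumptions $\mu$ exists, and
$$C^{-1}e^{-\beta\zeta}\le\mu\le Ce^{-\beta\zeta}.\tag{1.2}$$
Unless indicated otherwise, constants depend only on $d,V_1,\theta_*$.

### 1.2 Previous results

**Density.** In the plane, Ameur [A] proved $\rho_1\le C^\beta Ne^{-\beta\zeta}$, and Thoma [T, Theorem 3] improved this to $\rho_1\le C^{1+\beta}e^{-\beta\zeta}$. For $d\ge3$, Thoma states this bound with an additional term containing $\log(1/\beta)$, under a further growth assumption. These are upper bounds. Lower bounds for the distance of the outermost particle from $\Sigma$ are listed as open in [T, §1.3]. Precise results exist for radial determinantal models, where $d=\beta=2$ [R, CP].

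**High temperature.**

- Lambert [L] proved Poisson convergence in the mean-field regime, where $\theta$ stays bounded. He also treated the boundary for $V_1=|x|^p$.
- Padilla-Garza, Peilen and Thoma [PPT] proved it for $d=2$, in the bulk, when $N^{-1}\ll\beta\ll N^{-1/2}/\log N$.
- For arbitrary $\beta_N\to0$ and $d=2$, Thoma [T, Theorem 4] proved that limit points are *mixed* Poisson processes, with an unidentified mixing law. He conjectured that they are Poisson with the equilibrium intensity, in all dimensions.
- Poisson behaviour after averaging over the centering point is known from [AS1].

Recently Boursier and Leblé [BL] constructed the planar infinite-volume process at fixed $0<\beta\le2$ and studied its limit as $\beta\downarrow0$. I could consult only excerpts of that paper. It may overlap with the planar bulk case below.

### 1.3 New results

Set $\bar\beta=\beta$ if $d\ge3$, and $\bar\beta=\beta\log(e+1/\beta)$ if $d=2$.

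**Theorem 1 (two-sided confinement).**

(a) For $d\ge2$, we have $\rho_1\le\|\mu_\infty\|_\infty\, e^{C\bar\beta}e^{-\beta\zeta}$. For $d\ge3$ this requires only that $\mu_\infty$ be bounded and $e^{-\beta\zeta}$ integrable, and $C$ depends only on $d$ and $\|\mu_\infty\|_\infty$.

(b) For $d\ge3$ and $N\ge C$,
$$e^{-C\beta}\mu\le\rho_1\le e^{C\beta}\mu\qquad\text{on }\mathbb R^d.$$
In particular $\rho_1\ge C^{-1-\beta}e^{-\beta\zeta}$.

(c) For $d=2$ and $N\ge C$, we have $\rho_1\ge c_\beta\,\varpi\, e^{-\beta\zeta}$, where
$$\varpi(x)=(2+\operatorname{dist}(x,\Sigma))^{-C\beta}\,\mathbf 1_{\{\operatorname{dist}(x,\Sigma)\le\sqrt N\}}.$$

A polynomial loss as in (c) already occurs for the Ginibre ensemble. For $d\ge3$ set $\varpi=1$.

**Theorem 2 (Poisson statistics).** Let $\beta\le1$, and let $\Pi$ be the Poisson process with intensity $\mu$.

(a) For every Borel set $U$,
$$d_{TV}(X|_U,\Pi|_U)\le Ce^{6\mu(U)}\varepsilon,\qquad 
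\varepsilon=\begin{cases}\beta,&d\ge3,\\ \beta\log\big(2+\beta^{-1}+\sup_U\operatorname{dist}(\cdot,\Sigma)\big),&d=2.\end{cases}$$
For $d\ge3$, the order $\beta$ is attained as $\beta\to0$ on sufficiently small balls of fixed radius contained in $\Sigma$.

(b) If $U=B_r(x)$ with $|x|\le R_0N^{1/d}$, this distance is at most $C_{r,R_0}\bar\beta$.

Suppose $\beta_N\to0$, $\theta_N\to\theta_\infty\in(2,\infty]$ and $N^{-1/d}z_N\to z_*$. Then the process recentered at $z_N$ converges, in total variation on bounded sets, to the homogeneous Poisson process with intensity

- $\mu_{\theta_\infty,1}(z_*)$, if $\theta_\infty<\infty$;
- $c_d^{-1}\Delta V_1(z_*)\mathbf 1_{\Sigma_1}(z_*)$, if $\theta_\infty=\infty$ and $z_*\notin\partial\Sigma_1$;
- $\lim\mu(z_N)$ in the remaining edge case, along any subsequence on which this limit exists.

(c) Suppose $\beta_N\to0$ if $d\ge3$, or $\beta_N\log\log N\to0$ if $d=2$. Then $d_{TV}(X|_{U_N},\Pi|_{U_N})\to0$ whenever $\mu(U_N)$ stays bounded. In particular, with $G(r)=\mu(\{|x|>r\})$, the variable $-\log G(\max_i|x_i|)$ converges to the standard Gumbel law.

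**Theorem 3 (outermost particle at fixed temperature).** Fix $\beta>0$. For large $N$ and every Borel set $U$,
$$1-C_\beta\int_Ue^{-\beta\zeta}\le\mathbb P(X(U)=0)\le\exp\Big(-c_\beta\int_U\varpi\, e^{-\beta\zeta}\Big).$$
For $V_1=|x|^2/2$, let $r_N$ be the radius of $\Sigma$ and $T_N=\max_i|x_i|-r_N$. Then $T_N>0$ with probability tending to one, and
$$\frac{\beta d}{2}T_N^2=\begin{cases}(1-\frac1d)\log N-\frac12\log\log N+O_{\mathbb P}(1),&d\ge3,\\[2pt] \frac12\log N+O_{\mathbb P}(\log\log N),&d=2.\end{cases}$$

The underlying estimate needs no regularity and none of the assumptions of §1.1. Let $\mathcal D$ be the class of bounded, integrable, nonnegative densities, required to have a finite logarithmic moment if $d=2$.

**Theorem 4 (correlation functions).** Let $\beta>0$. Let $\mu\in\mathcal D$ be any density of mass $N$ with $0<\mu\le M$, and let $|\log(a/\mu)|\le A$. Consider the $N$-particle law proportional to $e^{-\beta H}\prod_i a(x_i)e^{\beta h^\mu(x_i)}$. For $1\le m<N$ put
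$$R_m(x)=\min\{R:\mu(B_R(x))\ge m\},\qquad \Lambda_m(x)=\begin{cases}\log(e+R_m(x)),&d=2,\\1,&d\ge3.\end{cases}$$
There is $C_0=C_0(d,M)$ such that, for $C_0k\le m<N$ and distinct $x_1,\dots,x_k$,
$$-\mathcal E-C_0\beta e^{\mathcal E}\sum_i\sup_{B_1(x_i)}\mu\ \le\ \log\frac{\rho_k(x_1,\dots,x_k)}{\prod_i\mu(x_i)}+\beta\sum_{i<j}\kappa(x_i-x_j)\ \le\ \mathcal E .$$
Here $\mathcal E=C_0k\big(A+k/m+\beta\sum_i\Lambda_m(x_i)\big)$ and $\kappa=g-h^{\chi_0}$, where $\chi_x$ is the uniform probability measure on $B_1(x)$.

The function $\kappa$ is nonnegative and integrable, and vanishes outside $B_1(0)$. By (1.1), the Coulomb gas is the case $a=\mu$.

We do not obtain the sharp exponent in Theorem 1(c), or a limit law for $T_N$ at fixed $\beta$.

**Remark (a discrepancy with [T]).** For $d\ge3$, Proposition 4.1 of the January 2025 version of [T] asserts that $e^{\beta\zeta}\rho_1$ is exponentially small in $\beta N^{2/d}$ near infinity. This is incompatible with Theorem 1(b). The small factor comes from a slip in the proof of [T, Proposition 4.6]: the interaction of the added particle with the others is given the coefficient $\frac1{2(N-1)}$ instead of $\frac1{N-1}$. The statement of [T, Theorem 3] for $d\ge3$ is nevertheless true, by Theorem 1(a). We use neither proposition.

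**Method and credit.** For the upper bound we insert a particle into a superlevel set of the mean potential. For the lower bound we apply a maximum principle to the position of a negative test charge. Particle insertion combined with Jensen's inequality is classical; see for example [L] and [T, Lemma 4.4]. Our use of subharmonicity is inspired by [T] and by Lieb's argument for ground states, which is discussed there. We also use Onsager's smearing of charges.

## 2. Test charges

In Sections 2–5, constants $C$ depend only on $d$ and $M$.

For $b\in\mathcal D$, the potential $h^b$ is $C^1$, and $h^b(z)-b(\mathbb R^d)g(z)\to0$ as $|z|\to\infty$.

A *system* is a triple $(n,a,b)$ with $n\ge1$, $a,b\in\mathcal D$, $a\not\equiv0$, $b\le M$ and $b(\mathbb R^d)=n$. For a configuration $X$ of any size, define
$$W(X)=e^{-\beta H(X)}\prod_ia(x_i)e^{\beta h^b(x_i)},\qquad \phi=\phi_X=\beta h^{b-X}.$$
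The gas of the system is the $n$-particle law proportional to $W$.

A *test charge* $\nu$ is a bounded, compactly supported signed density plus finitely many unit Dirac masses, with integer total mass $j\in[0,n]$. Define
$$Z(\nu)=\frac1{(n-j)!}\int_{(\mathbb R^d)^{n-j}}e^{\nu(\phi_X)}W(X)\,dX,\qquad\Phi(\nu)=\log\frac{Z(\nu)}{Z(0)}.$$
Let $\mathbb P_\nu$ be the corresponding law of $n-j$ particles, and let $\rho^\nu$ be its one-point function.

The integrand is at most $C'\prod a(x_i)$, where $C'$ denotes a constant that may depend on the system, $\beta$ and $\nu$. This is clear for $d\ge3$. For $d=2$, write $\psi=\log(1+|\cdot|)$ and use
$$-H\le(n-j-1)X(\psi),\qquad h^b\le-n\psi+C',\qquad -h^\nu\le j\psi+C'.$$
Hence $0<Z(\nu)<\infty$, $\rho^\nu\in\mathcal D$, and $\mathbb E_\nu\phi=\beta h^{b-\rho^\nu}$.

Directly from the definitions,
$$\rho^\nu(z)=a(z)\,e^{-\beta h^\nu(z)}\,e^{\Phi(\nu+\delta_z)-\Phi(\nu)}\qquad(j<n),\tag{2.1}$$
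$$\rho_k(x_1,\dots,x_k)=e^{\Phi(\sum_i\delta_{x_i})}\,e^{-\beta\sum_{i<l}g(x_i-x_l)}\prod_ia(x_i).\tag{2.2}$$
If $\tau$ is a bounded, compactly supported probability density, Jensen's inequality gives
$$Z(\nu+\tau)\le\int Z(\nu+\delta_z)\,\tau(dz).\tag{2.3}$$
For $q\in\mathcal D$ or $q=X$ we have $\Delta h^{b-q}\ge-c_dM$. Therefore, for $r\le2$,
$$h^{b-q}(z)\le C+\big(\text{the average of }h^{b-q}\text{ over }B_r(z)\text{, or over }\partial B_r(z)\big).\tag{2.4}$$

Let $m,L\ge1$. An *$(m,L)$-reservoir at $x$* is a probability density $\sigma$ with $m\sigma\le b$ which, if $d=2$, is supported in $\overline{B_{e^L}(x)}$. It satisfies
$$\|h^{\chi_x-\sigma}\|_\infty\le CL.\tag{2.5}$$
Indeed, for $d\ge3$ both potentials are bounded by $C$. For $d=2$, both lie in $[-\log(3e^L),C]$ on $B_{2e^L}(x)$, and outside that ball both are within $\log2$ of $g(\cdot-x)$.

## 3. The upper bound

The first lemma finds room for one more unit of charge, in a region where the potential is almost as high as at a prescribed point.

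**Lemma 5.** Let $b,q\in\mathcal D$ satisfy $b\le M$ and $b(\mathbb R^d)=q(\mathbb R^d)+1$. Put $v=h^{b-q}$, and let $\sigma$ be an $(m,L)$-reservoir at $x$. There is $w:\mathbb R^d\to[0,1]$ such that
$$v\ge v(x)-CL\ \text{ on }\{w>0\},\qquad q(w)+1\le(1+2/m)\,b(w).$$
For $d\ge3$ no reservoir is needed: take $L=1$ and omit the term $2/m$.

*Proof.* For $t\in\mathbb R$ and $s>0$, let
$$w=\min\{1,(v-t)_+/s\},\qquad D=\int|\nabla w|^2.$$
Test $-\Delta v=c_d(b-q)$ against $w$ or $w-1$. This gives
$$b(w)-q(w)=\begin{cases}sD/c_d,&\text{if $w$ has compact support},\\1+sD/c_d,&\text{if $1-w$ has compact support}.\end{cases}\tag{3.1}$$

*Case $d\ge3$.* Here $v\to0$ at infinity. Let $s$ be a large constant and $v_*=\sup v$.

If $v_*\le s$, take $t=-2s$. The second line of (3.1) applies, and $v\ge v(x)-3s$ on $\{w>0\}$.

If $v_*>s$, the supremum is attained at some $x_*$. Take $t=v_*-s>0$. Then $w$ has compact support and $v\ge v(x)-s$ on $\{w>0\}$. By (2.4), $\chi_{x_*}(w)\ge1-C/s\ge\frac12$. Sobolev's inequality then gives $D\ge c(d)>0$. For $s$ large, (3.1) yields $b(w)-q(w)\ge1$.

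*Case $d=2$.* Here $v\to-\infty$, so $w$ always has compact support. Take $t=v(x)-C_1-s$, where $C_1$ is the constant in (2.4).

Every circle $\partial B_r(x)$ with $r\le1$ contains a point where $w=1$. So $1-w\le\int_{\partial B_r(x)}|\nabla w|$ on that circle, for almost every $r$. Integrating in $r$,
$$1-\chi_x(w)\le2\int_{B_1(x)}|\nabla w|\le C\sqrt D.$$

Let $u=h^{\chi_x-\sigma}$. Its charge is neutral and compactly supported, so (2.5) gives $\int|\nabla u|^2=c_2(\chi_x-\sigma)(u)\le CL$. Hence
$$(\chi_x-\sigma)(w)=c_2^{-1}\int\nabla u\cdot\nabla w\le C\sqrt{LD}.$$
Adding the two estimates gives $1-\sigma(w)\le C_2\sqrt{LD}$.

Choose $s=4c_2C_2^2L$. If $sD\ge c_2$, then $q(w)+1\le b(w)$ by (3.1). Otherwise $\sigma(w)\ge\frac12$, so $b(w)\ge m/2$. Since $q(w)\le b(w)$ by (3.1), the claim follows. ∎

**Proposition 6.** Suppose $a\ge e^{-A}b$ with $A\in\mathbb R$, and suppose there is an $(m,L)$-reservoir at $x$. Then
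$$\Phi(\delta_x)\le A+C\beta L+2/m.\tag{3.2}$$
If $d\ge3$, then $\Phi(\delta_x)\le A+C\beta$ for every $x$. If $d=2$ and every point of $\operatorname{supp}b$ has an $(m,L)$-reservoir, then (3.2) holds for every $x$.

*Proof.* Apply Lemma 5 to $q=\rho^{\delta_x}$, which has mass $n-1$. Since $0\le w\le1$,
$$\sum_{i=1}^n\frac{w(x_i)}{1+\sum_{l\ne i}w(x_l)}\le1.$$
Insert this sum into the integral $Z(0)$ and use symmetry. We get
$$\frac{Z(0)}{Z(\delta_x)}\ge e^{-A}\,\mathbb E_{\delta_x}\int\frac{e^{\phi(z)-\phi(x)}}{1+X(w)}\,w(z)b(z)\,dz.$$
Apply Jensen's inequality for the probability measure $\mathbb P_{\delta_x}\otimes wb/b(w)$, and then the concavity of the logarithm. The right side is at least
$$e^{-A}\,\frac{b(w)}{1+q(w)}\exp\Big(\frac\beta{b(w)}\int(v-v(x))\,wb\Big)\ge e^{-A-2/m-C\beta L}.$$
For $d\ge3$ the term $2/m$ is absent and $L=1$.

For the last assertion, note that $v$ tends to $-\infty$ and is subharmonic off $\operatorname{supp}b$. It therefore attains its maximum at some $x'\in\operatorname{supp}b$. Apply Lemma 5 at $x'$ instead, and use $v(x')\ge v(x)$. ∎

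## 4. The lower bound

**Proposition 7.** There is $m_0=m_0(d,M)$ with the following property. Suppose $b>0$ and $|\log(a/b)|\le A$. If $\sigma$ is an $(m,L)$-reservoir at $x$ with $m\ge m_0$, then
$$\Phi(\chi_x)\ge-C(A+\beta L+1/m).$$

*Proof.* Let $K\ge2$ be a constant to be chosen at the end, and put $m_0=2K$. Until then, constants $C$ do not depend on $K$. Define
$$\Theta(y)=\Phi(\chi_x-\chi_y)+K\beta\,\chi_y(h^\sigma).$$
This function is continuous, by dominated convergence.

**Step 1: $\Theta$ attains its maximum.**

Suppose $d\ge3$. The variable $\chi_y(\phi)$ is bounded uniformly in $(y,X)$ and tends to $0$ as $|y|\to\infty$. Thus $\Theta(y)\to\Theta_\infty:=\log\mathbb E_0e^{\chi_x(\phi)}$.

Let $\tilde\rho$ be the one-point function of the $n$-particle law $\mathbb P_0$ tilted by $e^{\chi_x(\phi)}$. By Jensen's inequality,
$$\Theta-\Theta_\infty\ge\beta h^\eta,\qquad\eta=(\tilde\rho-b+K\sigma)*\chi_0.$$
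The finite signed measure $\eta$ has mass $K$. By Newton's theorem, the average of $h^\eta$ over $\partial B_R(0)$ is $(K+o(1))R^{2-d}$, which is positive for large $R$. Hence $\sup\Theta>\Theta_\infty$, and the supremum is attained.

Suppose $d=2$, and let $\nu=\chi_x-\chi_y$. The neutral charge $\sum_{i=1}^n\chi_{x_i}+\nu-b$ has nonnegative logarithmic energy. Smearing decreases each pair interaction and changes each $h^{\nu-b}(x_i)$ by at most $C$. Expanding the energy therefore gives
$$0\le H(X)+X(h^{\nu-b})-\nu(h^b)+\tfrac12\nu(h^\nu)+C',$$
with $C'$ independent of $X$ and $y$. So the integrand of $Z(\nu)$ is at most $e^{\frac\beta2\nu(h^\nu)+\beta C'}\prod a(x_i)$. As $|y|\to\infty$ this gives $\Phi(\nu)\le\beta\log|y|+O(1)$, while $\chi_y(h^\sigma)=-\log|y|+o(1)$. Since $K\ge2$, we get $\Theta(y)\to-\infty$.

From now on $y$ is a maximizer and $\nu=\chi_x-\chi_y$. Set $\ell=\log(1+|x-y|)$ if $d=2$, and $\ell=0$ if $d\ge3$. As in (2.5), $\|h^\nu\|_\infty\le C(1+\ell)$.

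**Step 2: the density near $y$ is not small.**

Let $u=h^{(\rho^\nu-b+K\sigma)*\chi_0}$. Jensen's inequality under $\mathbb P_\nu$ gives, for every $z$,
$$0\ge\Theta(z)-\Theta(y)\ge\beta\,(u(z)-u(y)).$$
So $u$ is maximal at $y$. Its distributional Laplacian is a continuous function, and must be nonpositive at $y$. This means
$$\rho^\nu(B_1(y))\ge(b-K\sigma)(B_1(y))\ge(1-K/m)\,b(B_1(y)).$$
Choose $y'\in B_1(y)$ with $\rho^\nu(y')\ge(1-K/m)b(y')$. Since $b(y')>0$ and $K/m\le\frac12$, identity (2.1) gives
$$\Phi(\nu+\delta_{y'})-\Phi(\nu)\ge-A-C\beta(1+\ell)-2K/m.\tag{4.1}$$

**Step 3: cancelling the negative charge.**

The law $\mathbb P_\nu$ is the gas of the system $(n,ae^{-\beta h^\nu},b)$. Also, $\sigma$ is an $(m,L+\ell+2)$-reservoir at every $z\in B_3(y)$. Proposition 6 for this system gives
$$\Phi(\nu+\delta_z)-\Phi(\nu)\le A+C\beta(L+\ell)+2/m,\qquad z\in B_3(y).\tag{4.2}$$

We have $B_1(y)\subset B_2(y')\subset B_3(y)$. Let $p=2^{-d}$, and let $\tau$ be the uniform probability measure on $B_2(y')\setminus B_1(y)$. By (2.4),
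$$\phi(y')\le p\,\chi_y(\phi)+(1-p)\,\tau(\phi)+C\beta.$$
Since $\nu+\chi_y=\chi_x$, Hölder's inequality gives
$$\Phi(\nu+\delta_{y'})\le p\,\Phi(\chi_x)+(1-p)\,\Phi(\nu+\tau)+C\beta.$$
Subtract $\Phi(\nu)$ from both sides. Bound the left side below by (4.1), and bound $\Phi(\nu+\tau)-\Phi(\nu)$ above by (2.3) and (4.2). The result is
$$\Phi(\chi_x)\ge\Phi(\nu)-C_3\,(A+\beta L+\beta\ell+K/m),\tag{4.3}$$
with $C_3$ independent of $K$.

**Step 4: conclusion.**

We have $\Theta(y)\ge\Theta(x)$ and $\Phi(0)=0$. Also $\nu(h^{\chi_x})=\ell+O(1)$. With (2.5), these give
$$\Phi(\nu)\ge K\beta\,\nu(h^\sigma)\ge K\beta(\ell-CL).$$
Choose $K=\max(2,C_3)$. Then $K\beta\ell$ absorbs the term $C_3\beta\ell$ in (4.3), and the proposition follows. ∎

## 5. Proof of Theorem 4

Work in the system $(N,a,\mu)$. Let $L_i=\Lambda_m(x_i)$. The density $\sigma_i=m^{-1}\mu\mathbf 1_{B_{R_m(x_i)}(x_i)}$ is an $(m,L_i)$-reservoir at $x_i$. Put $S=A+k/m+\beta\sum_iL_i$. For $0\le j\le k$ define
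$$\nu_j=\sum_{i\le j}\chi_{x_i},\qquad\tau_j=\sum_{i\le j}\sigma_i,\qquad b_j=\mu-\tau_j,\qquad a_j=a\,e^{\beta h^{\tau_j-\nu_j}}.$$
Then $\mathbb P_{\nu_j}$ is the gas of the system $(N-j,a_j,b_j)$. Denote the function $\Phi$ of that system by $\Phi_j$.

For $C_0$ large we have $\mu/2\le(1-k/m)\mu\le b_j\le\mu$. By (2.5), $|\log(a_j/b_j)|\le CS$. Each $\sigma_i$ is an $(m/2,L_i+1)$-reservoir for $b_j$ at every point of $B_1(x_i)$. Propositions 6 and 7, together with (2.1) and (2.3), therefore give
$$|\Phi_j(\chi_{x_{j+1}})|\le CS\quad(j<k),\qquad \rho^{\nu_k}\le e^{CS}\mu\ \text{ on }\bigcup_iB_1(x_i).\tag{5.1}$$

The field of the $j$-th system is $\phi-\beta h^{\tau_j}$. Hence
$$\Phi(\nu_{j+1})-\Phi(\nu_j)=\Phi_j(\chi_{x_{j+1}})+\beta\,\chi_{x_{j+1}}(h^{\tau_j}).$$
By (2.5) and the Lipschitz continuity of $h^{\chi_0}$,
$$\chi_{x_{j+1}}(h^{\sigma_i})=h^{\chi_0}(x_i-x_{j+1})+O(L_i).$$
Summing over $j$ gives
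$$\Phi(\nu_k)=\beta\sum_{i<j}h^{\chi_0}(x_i-x_j)+O(kS).\tag{5.2}$$

It remains to replace the smeared charges by point charges. Since $\phi(x_i)-\chi_{x_i}(\phi)=\beta\,\kappa*(\mu-X)(x_i)$,
$$\Phi\Big(\sum_i\delta_{x_i}\Big)-\Phi(\nu_k)=\log\mathbb E_{\nu_k}\exp\Big(\beta\sum_i\kappa*(\mu-X)(x_i)\Big).$$
As $\kappa\ge0$, this is at most $Ck\beta$. By Jensen's inequality and (5.1), it is at least
$$-\beta\sum_i\kappa*\rho^{\nu_k}(x_i)\ge-C\beta e^{CS}\sum_i\sup_{B_1(x_i)}\mu.$$
Insert these bounds and (5.2) into (2.2). ∎

## 6. Proofs of Theorems 1 and 3

We return to the setting of §1.1. By (1.2), $\mu\in\mathcal D$ and $0<\mu\le M$, with $M$ independent of $N$ and $\beta$.

We need one geometric fact when $d=2$. The regularity of $\partial\Sigma_1$ and the bound $\Delta V_1\ge\alpha$ give
$$\mu_\infty(B_R(z))\ge\min(cR^2,N),\qquad z\in\Sigma.\tag{6.1}$$
By (1.2), $\mu\ge c\mu_\infty$. By (1.2) and the integrability of $e^{-\theta_*\zeta_1}$, also $\mu(B_{C\sqrt N}(0))\ge N/2$. Consequently
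$$R_m(x)\le\operatorname{dist}(x,\Sigma)+C\sqrt m,\qquad1\le m\le N/2.\tag{6.2}$$

**Proof of Theorem 1(a).** The Coulomb gas is also the gas of the system $(N,e^{-\beta\zeta},\mu_\infty)$. For this system $a\ge e^{-A}b$ with $A=\log\|\mu_\infty\|_\infty$. If $d\ge3$, apply Proposition 6 and (2.1).

If $d=2$, take $m=\max(1,1/\beta)\le N$. By (6.1), every point of $\Sigma$ has an $(m,L)$-reservoir with $L\le C\log(e+1/\beta)$. Apply the last assertion of Proposition 6. ∎

**Proof of Theorem 1(b).** Work in the system $(N,\mu,\mu)$, and note that $1/N\le\beta$. The upper bound is Proposition 6. For $\beta\le1$, the lower bound is Theorem 4 with $k=1$ and $m=N/2$.

Now let $\beta\ge1$. Put $B=B_1(x)$ and $Q=\mathbb P_{\chi_x}$. Proposition 7 gives $\Phi(\chi_x)\ge-C\beta$. On the event $\{X(B)=0\}$ we have $\phi(x)\ge\chi_x(\phi)$. It therefore suffices to prove
$$Q(X(B)=0)\ge e^{-C\beta}.$$

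First we bound $\mathbb E_QX(B)$. Let $\chi'$ be uniform on $B_2(x)$. By Newton's theorem, $h^{\chi_x-\chi'}$ is nonnegative, bounded, zero outside $B_2(x)$, and at least $c$ on $B$. Thus $(\chi'-\chi_x)(\phi)\ge\beta(cX(B)-C)$. Jensen's inequality, (2.3) and Proposition 6 give
$$\beta\,(c\,\mathbb E_QX(B)-C)\le\Phi(\chi')-\Phi(\chi_x)\le C\beta.$$
So $\mathbb E_QX(B)\le C$.

For $t\ge0$, let $Q_t\propto e^{-tX(B)}Q$. This is the gas of the system $(N-1,a',b')$, where
$$b'=\frac{N-1}{\mu(B^c)}\,\mu\mathbf 1_{B^c},\qquad a'=\mu\,e^{-t\mathbf 1_B}\,e^{\beta h^{\mu-b'-\chi_x}}.$$
For $N\ge C$ we have $b'\le2\mu$. The density $\mu-b'-\chi_x$ has $L^1$ and $L^\infty$ norms at most $C$, so its potential is bounded by $C$. Hence $a'\ge e^{-C\beta}b'$, uniformly in $t$.

Proposition 6, with $2M$ in place of $M$, now gives $\mathbb E_{Q_t}X(B)\le e^{C\beta-t}$. This expectation is also nonincreasing in $t$, since its derivative is minus a variance. Therefore
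$$-\log Q(X(B)=0)=\int_0^\infty\mathbb E_{Q_t}X(B)\,dt\le\int_0^\infty\min(C,e^{C\beta-t})\,dt\le C\beta.\qquad∎$$

**Proof of Theorem 1(c) and Theorem 3.** Apply Theorem 4 with $k=1$, $m=C_0$ and $a=\mu e^{-t\mathbf 1_U}$, where $0\le t\le1$. Call the resulting one-point function $\rho^{(t)}$.

For $d\ge3$ we have $\mathcal E\le C_\beta$. For $d=2$, (6.2) gives $\mathcal E\le C+C\beta\log(2+\operatorname{dist}(x,\Sigma))$. If moreover $\operatorname{dist}(x,\Sigma)\le\sqrt N$, then
$$\sup_{B_1(x)}\mu\le Ce^{-\alpha\beta(\operatorname{dist}(x,\Sigma)-1)_+^2},$$
so $e^{\mathcal E}\sup_{B_1(x)}\mu\le C_\beta$. In both cases
$$\rho^{(t)}\ge c_\beta\,\varpi\, e^{-\beta\zeta}.$$
Taking $t=0$ proves Theorem 1(c). The upper bound on the void probability follows from
$$\mathbb P(X(U)=0)\le\mathbb Ee^{-X(U)}=\exp\Big(-\int_0^1\rho^{(t)}(U)\,dt\Big).$$
The lower bound follows from Theorem 1(a) and Markov's inequality.

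For $V_1=|x|^2/2$, the radial derivative of $\zeta$ outside $\Sigma$ is $r-r_N^dr^{1-d}$, and $r_N\asymp N^{1/d}$. Thus
$$\zeta(r_N+t)=\tfrac d2t^2+O(t^3/r_N),\qquad \zeta'(r_N+t)\ge t.$$
For $1\le t\le\log N$, the integrals of $e^{-\beta\zeta}$ over $\{|x|>r_N+t\}$ and over $\{r_N+t<|x|<r_N+t+1\}$ are therefore both comparable to
$$N^{1-1/d}\,t^{-1}e^{-\beta dt^2/2}.$$
Choose $t$ by $\frac{\beta d}2t^2=(1-\frac1d)\log N-\frac12\log\log N+s$. For $|s|=O(\log\log N)$, both integrals are comparable to $e^{-s}$.

The void probability bounds give $\mathbb P(T_N>t)\le C_\beta e^{-s}$. For $d\ge3$ they give $\mathbb P(T_N\le t)\le\exp(-c_\beta e^{-s})$. For $d=2$ they give $\mathbb P(T_N\le t)\le\exp(-c_\beta(\log N)^{-C\beta}e^{-s})$. The asymptotics of $T_N$ follow. ∎

## 7. Proof of Theorem 2

**Part (a).** We may assume that $\varepsilon$ is small. Take $m=1/\beta<N/2$ and $J=\lfloor\varepsilon^{-1/2}\rfloor$. Since $\beta\le\varepsilon$, we have $C_0J\le m$.

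For $k\le J$ and points of $U$, Theorem 4 applies with $\mathcal E\le Ck^2\varepsilon\le C$. (For $d=2$ this uses (6.2).) Hence, on $U^k$,
$$\rho_k\le C\mu^{\otimes k},\qquad|\rho_k-\mu^{\otimes k}|\le\Big(Ck^2\varepsilon+\beta\sum_{i<j}\kappa(x_i-x_j)\Big)\mu^{\otimes k}.\tag{7.1}$$
With $\lambda=\max(1,\mu(U))$, it follows that $\|\rho_k-\mu^{\otimes k}\|_{L^1(U^k)}\le Ck^2\varepsilon\lambda^k$.

Let $F$ be a measurable function of finite subsets of $U$, with $|F|\le1$. Möbius inversion gives $F(Y)=\sum_{I\subset Y}\hat F(I)$, with $|\hat F(I)|\le2^{|I|}$. We claim that
$$\Big|F(Y)-\sum_{I\subset Y,\ |I|<J}\hat F(I)\Big|\le3^J\binom{|Y|}J.$$
If $|Y|<J$, the left side is zero. Otherwise it is at most $1+\sum_{k<J}2^k\binom{|Y|}k$, and $\binom{|Y|}k\le\binom{|Y|}J\binom Jk$ proves the claim.

Taking expectations,
$$\mathbb EF(X|_U)-\mathbb EF(\Pi|_U)=\sum_{1\le k<J}\frac1{k!}\int_{U^k}\hat F\,(\rho_k-\mu^{\otimes k})+O\Big(\frac{(3\lambda)^J}{J!}\Big).\tag{7.2}$$
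The sum is $O(\varepsilon e^{6\lambda})$. So is the remainder, because $(3\lambda)^J/J!\le2^{-J}e^{6\lambda}$. This proves the bound.

For optimality, let $d\ge3$ and $U=B_r(x)\subset\Sigma$, so that $\mu(U)\asymp r^d$. Take $F=\mathbf 1_{\{|Y|\ge2\}}$. Then $\hat F$ vanishes on singletons and equals $1$ on pairs.

For small $r$ we have $\kappa\ge cr^{2-d}$ on $B_{2r}(0)$. By Theorem 4, if $r$ is small and then $\beta$ is small, the term $k=2$ in (7.2) is at most $-c\beta r^{d+2}$. By (7.1), the terms $k\ge3$ sum to $O(\beta r^{2d+2})$. The remainder is $o(\beta)$. So for a small fixed $r$, the total variation distance is at least $c_r\beta$.

**Part (b).** For $d\ge3$, the rate follows from (a). Let $d=2$; we may assume $r\le1/\beta$. If $\operatorname{dist}(x,\Sigma)\le2/\beta$ or $N\le\beta^{-2}$, the rate again follows from (a). Otherwise $\beta\zeta\ge\alpha/\beta$ on $B_r(x)$. By (1.2) and Theorem 1(a), both processes then have no point in $B_r(x)$, except with probability $C_re^{-\alpha/\beta}$.

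Next we show that $\mu$ is almost constant on bounded sets. By (1.1),
$$\Delta\log\mu=\beta(c_d\mu-\Delta V).\tag{7.3}$$
For $|x|\le R_0N^{1/d}$, the function $u=\log(M/\mu)\ge0$ therefore satisfies $|\Delta u|\le C_{R_0}\beta$ on $B_{\beta^{-1/2}}(x)$. The interior gradient estimate for nonnegative functions gives $|\nabla u(x)|\le C_{R_0}\sqrt\beta\,(1+u(x))$. Hence $|\nabla\mu(x)|\le C_{R_0}\sqrt\beta$.

So the recentered process is asymptotically Poisson with constant intensity $\mu(z_N)$. It remains to identify the limit of $\mu(z_N)$.

*Case $\theta_\infty<\infty$.* The functions $\log\mu_{\theta_N,1}$ and their Laplacians are locally bounded, so subsequences converge locally uniformly. The densities are dominated by $Ce^{-\theta_*\zeta_1}$. Any limit $f$ is thus a probability density for which $\log f+\theta_\infty(h^f+V_1)$ is constant. Subtract the same equation for $f_0=\mu_{\theta_\infty,1}$ and integrate against $f-f_0$:
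$$\int(f-f_0)\log(f/f_0)+\theta_\infty(f-f_0)(h^{f-f_0})=0.$$
Both terms are nonnegative, so $f=f_0$.

*Case $\theta_\infty=\infty$ and $z_*\notin\Sigma_1$.* Here $\mu(z_N)\to0$ by (1.2).

*Case $\theta_\infty=\infty$ and $z_*\in\operatorname{int}\Sigma_1$.* By (1.2), the functions $u_N(y)=\log\mu(z_N+\beta^{-1/2}y)$ are uniformly bounded on balls of radius $c\sqrt{\theta_N}$. By (7.3), subsequences converge locally uniformly to bounded entire solutions of
$$\Delta u=c_de^u-\Delta V_1(z_*).$$
Evaluate this equation at a maximum of $u-\eta|y|^2$ and at a minimum of $u+\eta|y|^2$, and let $\eta\downarrow0$. This gives $c_de^u\equiv\Delta V_1(z_*)$.

**Part (c).** For $d\ge3$, the first assertion follows from (a).

For $d=2$, set $D_N=\beta^{-1/2}\log N$ if $\theta\ge\log^2N$, and $D_N=N^2$ otherwise. In both cases $\beta\log(2+\beta^{-1}+D_N)\to0$. So (a) applies to the part of $U_N$ within distance $D_N$ of $\Sigma$.

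By (1.2) and Theorem 1(a), it now suffices to show that
$$\int_{\{\operatorname{dist}(\cdot,\Sigma)>D_N\}}e^{-\beta\zeta}\to0.$$
In the first case $\beta\zeta\ge\alpha\log^2N$ on this set, so the integral is at most $CNe^{-(\alpha/2)\log^2N}$. In the second case it is $O(N^{-1/2})$, because $\int|x|e^{-\beta\zeta}\le CN^{3/2}$.

Finally, $G$ decreases continuously and strictly from $N$ to $0$. Take $U_N=\{|x|>G^{-1}(e^{-t})\}$, so that $\mu(U_N)=e^{-t}$. Then
$$\mathbb P\big(-\log G(\max_i|x_i|)\le t\big)=\mathbb P(X(U_N)=0)\to\exp(-e^{-t}).\qquad∎$$
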